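\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\br}{\mathbb{R}}
\newcommand{\varep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Sharp Range of $L^p$ Resolvent Estimates\\ for the Stokes Operator in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge 4$ we determine the exponents $p$ for which the Stokes operator satisfies the resolvent estimate in $L^p_\sigma$ on all bounded Lipschitz domains in $\br^d$. They form the closed interval from $\max\{\frac32,\frac{2d}{d+3}\}$ to $\frac{2d}{d-3}$. For forces that need not be solenoidal the exact range is $|\frac1p-\frac12|\le\min\{\frac16,\frac{3}{2d}\}$. Sharpness is proved by constructing singular solutions with smooth data, which also show that the weak maximum principle for the Stokes system fails in Lipschitz domains for every $d\ge4$.
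\end{abstract}

\section{Introduction}

We study the resolvent problem
\begin{equation}\label{Stokes}
\left\{
\aligned
-\Delta u+\nabla\phi+\lambda u&=f &&\text{ in }\Omega,\\
\dv u&=0 &&\text{ in }\Omega,\\
u&=0 &&\text{ on }\partial\Omega
\endaligned
\right.
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\br^d$. The parameter $\lambda$ lies in the sector $\Sigma_\theta=\{\lambda\ne0:|\arg\lambda|<\pi-\theta\}$, with $0<\theta<\pi/2$. Each $f\in L^2(\Omega;\mathbb C^d)$ gives a unique velocity $u\in H^1_0(\Omega;\mathbb C^d)$, and we ask for which $p$ one has
\begin{equation}\label{res}
\|u\|_{L^p(\Omega)}\le \frac{C}{|\lambda|+r_0^{-2}}\,\|f\|_{L^p(\Omega)},\qquad r_0=\operatorname{diam}(\Omega).
\end{equation}
Shen \cite{Shen-2012} proved \eqref{res} for $d\ge3$ and
\begin{equation}\label{old}
\Big|\frac1p-\frac12\Big|<\frac1{2d}+\varep .
\end{equation}
For $d\ge4$ this has remained the best known range, and the sharp range is stated as an open question in \cite{Shen-2026}. We answer that question.

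Write $C^\infty_{0,\sigma}(\Omega)$ for the divergence-free test fields and $L^p_\sigma(\Omega)$ for their closure in $L^p$. For $d\ge4$ put
\[
p_-=\max\Big\{\frac32,\frac{2d}{d+3}\Big\},\qquad p_+=\frac{2d}{d-3}.
\]
The exponent conjugate to $p_-$ is $p_-'=\min\{3,p_+\}$.

\begin{thm}\label{main-1}
Suppose $d\ge4$ and $\Omega\subset\br^d$ is a bounded Lipschitz domain. For some $\varep>0$, determined by $d$ and the Lipschitz character of $\Omega$, estimate \eqref{res} holds for all $\lambda\in\Sigma_\theta$ in each of the following cases:
\begin{enumerate}
\item[(a)] $f\in L^2_\sigma(\Omega)\cap L^p(\Omega)$ and $p_--\varep<p<p_++\varep$;
\item[(b)] $f\in L^2(\Omega)\cap L^p(\Omega)$ and $p_--\varep<p<p_-'+\varep$.
\end{enumerate}
The constant $C$ is determined by $d$, $p$, $\theta$ and the Lipschitz character.
\end{thm}

For example, when $d=4$ the interval $[\frac85,\frac83]$ of \eqref{old} becomes $[\frac32,8]$ for solenoidal forces. None of the endpoints can be moved.

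\begin{thm}\label{main-2}
Let $d\ge4$ and $1\le p\le\infty$. If $p\notin[p_-,p_+]$, there is a bounded Lipschitz domain in $\br^d$ in which \eqref{res} fails for $f\in L^2_\sigma\cap L^p$, even if $\lambda$ is restricted to large positive numbers. If $p\notin[p_-,p_-']$, the same is true for $f\in L^2\cap L^p$.
\end{thm}

The main part of Theorem \ref{main-2} is a statement about the stationary system.

\begin{thm}\label{main-3}
Let $d\ge4$ and $p>\frac{2d}{d-3}$. There are a bounded Lipschitz domain $\Omega\subset\br^d$ with connected boundary and a force $f\in C^\infty_{0,\sigma}(\Omega)$ such that the $H^1_0$ solution of \eqref{Stokes} with $\lambda=0$ does not belong to $L^p(\Omega)$.
\end{thm}

Let $A$ be the self-adjoint Stokes operator in $L^2_\sigma(\Omega)$. The standard relation between resolvents and semigroups turns Theorems \ref{main-1} and \ref{main-2} into the following dichotomy.

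\begin{cor}
Let $d\ge4$ and $1<p<\infty$. If $p_-\le p\le p_+$, then $e^{-tA}$ restricts or extends to a bounded analytic semigroup on $L^p_\sigma(\Omega)$ for every bounded Lipschitz domain $\Omega\subset\br^d$. For any other $p$ there is such a domain for which it does not induce a strongly continuous semigroup on $L^p_\sigma(\Omega)$.
\end{cor}

Theorem \ref{main-3} also settles the corresponding questions for boundary value problems. We denote the nontangential maximal function of $v$ by $(v)^*$.

\begin{cor}\label{cor-D}
Let $d\ge4$ and $q>\frac{2(d-1)}{d-3}$. In some bounded Lipschitz domain in $\br^d$, the solution $v$ of the $L^2$ Dirichlet problem for the Stokes system with suitable smooth data is unbounded, and $(v)^*\notin L^q(\partial\Omega)$. Moreover, for every $s>\frac{2d}{d-1}$ the $W^{1,s}$ estimate for the stationary Stokes system fails in some bounded Lipschitz domain.
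\end{cor}

In smooth domains \eqref{res} is classical for $1<p<\infty$ \cite{Giga}, and the $L^\infty$ estimate for solenoidal forces is proved in \cite{AGH}. Geng and Shen \cite{GS-1,GS-2} extended both results to $C^1$ domains. For Lipschitz domains, Deuring \cite{Deuring} showed that \eqref{res} can fail in $\br^3$ for general forces and large $p$. Maximal regularity and gradient estimates in the range \eqref{old} were obtained in \cite{KW,Tolksdorf}, and planar domains were treated in \cite{GT,GS-2}. The work closest to ours is \cite{Shen-2026}. There Shen proves the estimate for solenoidal forces in three dimensions for $\frac32-\varep<p\le\infty$. He also shows that it can fail for $1<p<\frac32$ whenever $d\ge3$, so that part of Theorem \ref{main-2} is due to him.

The $L^2$ Dirichlet problem for the Stokes system was solved in \cite{FKV}. The weak maximum principle holds for $d=3$ \cite{Shen-1995}. For $d\ge4$, Kilty \cite{Kilty} solved the $L^q$ problem for $2-\varep<q<\frac{2(d-1)}{d-3}+\varep$, and Geng and Kilty \cite{GK} proved the $W^{1,s}$ estimate for $|\frac1s-\frac12|<\frac1{2d}+\varep$. By Corollary \ref{cor-D}, the upper ends of both ranges are sharp. This runs against the expectation, recorded in \cite{MS}, that the Dirichlet problem is solvable up to $q=\infty$, as it is in domains with a conical point \cite{DM}.

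The proof of Theorem \ref{main-1} separates two scales. Below the scale $|\lambda|^{-1/2}$ the stationary theory applies, and it produces the exponent $p_+$. Above that scale we show that the $L^2$ averages of $u$ satisfy the resolvent estimate for every $p>2$. We localize to balls of radius $N|\lambda|^{-1/2}$ with $N$ large and control the pressure through a Neumann problem. This idea comes from Abe, Giga and Hieber \cite{AGH}, and was developed for rough boundaries in \cite{GS-2,Shen-2026}. Those papers estimate $u$ pointwise. Working with $L^2$ averages removes the restriction on the dimension.

Theorem \ref{main-3} rests on a mechanism in $\br^n$, $n=d-1\ge3$. A plate of size $\rho$ in a flow of unit speed carries a pressure $P\approx1/\rho$. Nearly $\rho^{2-n}$ such plates can be placed in the flow before they screen one another; this is the critical density familiar from homogenization \cite{Allaire}. Since curves have zero capacity, the plates can be joined by a thin tree. We hollow out the tree and pierce it at its tips and at its root. The pressure $P$ then drives a jet through the hole at the root. If this hole has radius $r\approx\rho^{2/n}$, the jet has speed $Pr\approx r^{1-n/2}$, which is the largest that the energy allows. All of this holds up to small powers of $\rho$. Next we extend the tree in the $x_d$ direction and obtain a Lipschitz graph, on which the shear is amplified by almost $r^{-n/2}$ on a flat piece of size almost $r$. Repeating the construction on that piece gives a solution that grows almost like $|x|^{-(d-3)/2}$.

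Section 2 collects local estimates, and Section 3 proves the large-scale resolvent estimate. The hollow tree is built in Section 4 and turned into a Lipschitz graph in Section 5. The results stated above are proved in Section 6.

\section{Local estimates for the stationary system}

This section concerns weak solutions of
\begin{equation}\label{stat}
-\Delta u+\nabla\phi=f,\qquad \dv u=0 .
\end{equation}
Let $\cV(D)$ be the space of divergence-free fields in $H^1_0(D)$, extended by zero and normed by $\|\nabla u\|_{L^2}$. We write $B_R=B(0,R)$ and $B_R^+=B_R\cap\{x_d>0\}$.

We use four known facts about a bounded Lipschitz domain $D$ of unit diameter. The constants and exponents in them depend only on the dimension and the Lipschitz character.

\medskip\noindent
{\bf (B)} \cite[Chapter III]{Galdi} The space $C^\infty_{0,\sigma}(D)$ is dense in $\cV(D)$. Bogovski\u{\i}'s operator satisfies $\dv\cB g=g$ if $g$ has mean zero. It is bounded from $L^2$ to $H^1_0$ and from $H_0^1$ to $H^2_0$, and it preserves $C_0^\infty$. By duality, $\inf_c\|\phi-c\|_{L^2}\le C\|\nabla\phi\|_{H^{-1}}$. The $L^2$ bounds are invariant under dilation. With homogeneous Sobolev spaces, and no condition on the mean, they also hold above a Lipschitz graph and outside a ball.

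\medskip\noindent
{\bf (H)} \cite{FMM} The orthogonal projection $\mathbb P$ onto $L^2_\sigma(D)$ is bounded in the $L^p$ norm for $\frac32-\varep<p<3+\varep$.

\medskip\noindent
{\bf (W)} \cite{GK,MW} For some $q_0>\frac{2d}{d-1}$, the solution $u\in\cV(D)$ of \eqref{stat} satisfies $\|\nabla u\|_{L^{q_0}}\le C\|f\|_{W^{-1,q_0}}$. We take $q_0<\frac{2d}{d-2}$ and define $p_0>p_+$ by $\frac1{p_0}=\frac1{q_0}-\frac1d$. Sobolev's inequality then gives
\begin{equation}\label{W}
\|u\|_{L^{p_0}(D)}+\|\nabla u\|_{L^{q_0}(D)}\le C\|f\|_{L^2(D)}.
\end{equation}

\noindent
{\bf (R)} \cite{FKV,GK,MW} Suppose $\partial D$ is connected and $2\le q<2+\varep$. If $u\in H^1(D)$ solves \eqref{stat} with $f=0$, then $\|(\nabla u)^*\|_{L^q(\partial D)}\le C\|u\|_{W^{1,q}(\partial D)}$.

\medskip
Let $g\in H^1(B^+_{4R})$ be divergence free and vanish on the flat boundary. Take a cut-off function $\chi$ equal to one on $B_{3R}$, and set $g^\flat=\chi g-\cB(g\cdot\nabla\chi)$, with $\cB$ taken in the half-annulus. Then
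\begin{equation}\label{flat}
g^\flat\in\cV(B^+_{4R}),\qquad g^\flat=g\ \text{ in }B^+_{3R},\qquad \|\nabla g^\flat\|_{L^2}\le C\|\nabla g\|_{L^2(B^+_{4R})}.
\end{equation}

For $x\in\overline\Omega$ and $0<r\le cr_0$ we fix a ball or a coordinate cylinder $D(x,r)$ of controlled Lipschitz character such that $\Omega\cap B(x,r)\subset D(x,r)\subset\Omega\cap B(x,Cr)$.

\begin{lemma}\label{local}
Suppose $u\in H^1(D)$ solves \eqref{stat} in $D=D(x,2r)$ and vanishes on $\partial\Omega\cap B(x,2r)$. Put $E=\Omega\cap B(x,r)$. Then
\[
r^{-\frac d{p_0}}\|u\|_{L^{p_0}(E)}+r^{1-\frac d{q_0}}\|\nabla u\|_{L^{q_0}(E)}
\le Cr^{-\frac d2}\big\|\,|u|+r|\nabla u|+r^2|f|\,\big\|_{L^2(D)}.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and let $\phi$ have mean zero in $D$. Take $\chi\in C_0^\infty(B(x,2))$ equal to one on $B(x,1)$. The field $\tilde u=\chi u-\cB(u\cdot\nabla\chi)\in\cV(D)$ solves \eqref{stat} with force
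\begin{equation}\label{force}
\tilde f=\chi f-2(\nabla\chi\cdot\nabla)u-u\Delta\chi+\phi\nabla\chi+\Delta\cB(u\cdot\nabla\chi).
\end{equation}
By (B), both $\|\tilde f\|_{L^2}$ and $\|\cB(u\cdot\nabla\chi)\|_{H^2}$ are bounded by the right-hand side in the lemma. Now use \eqref{W} and $H^2\subset W^{1,q_0}\subset L^{p_0}$.
\end{proof}

\begin{lemma}\label{edge}
Let $U$ be the region above a Lipschitz graph through $0$. Suppose $u\in H^1(U\cap B_1)$ solves \eqref{stat} with $f=0$ and vanishes on $\partial U\cap B_1$. There are $c,\gamma\in(0,1)$ and $C$, depending only on $d$ and the Lipschitz constant, such that for $Y\subset\partial U\cap B_c$ and $0<h<c$,
\[
\frac1h\int_{U\cap Y_h}|\nabla u|^2\le C\,|\partial U\cap Y_{Ch}|^\gamma\int_{U\cap B_1}|\nabla u|^2 .
\]
Here $Y_h$ is the $h$-neighborhood of $Y$, and $|\cdot|$ is surface measure.
\end{lemma}

\begin{proof}
Fix $q\in(2,q_0)$ as in (R). Apply (R) in concentric coordinate cylinders, average over their size, and use Lemma \ref{local}. This bounds the $L^q$ norm on $\partial U$, near $0$, of a truncated nontangential maximal function of $\nabla u$ by $C\|\nabla u\|_{L^2(U\cap B_1)}$. Every point of $U\cap Y_h$ lies at height at most $Ch$ above a point of $\partial U\cap Y_{Ch}$. H\"older's inequality gives the result with $\gamma=1-2/q$.
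\end{proof}

In the next lemma it is essential that the constant does not depend on the Lipschitz constant. The proof uses Savar\'e's translation method \cite{Savare}.

\begin{lemma}\label{slab}
Let $\psi\ge0$ be a Lipschitz function with $\{0<x_d\le\psi(x')\}\subset B_1$, and let $U=\{x_d>\psi(x')\}$. Suppose $u\in H^1(U\cap B_3)$ solves \eqref{stat} with $f=0$ and vanishes on $\partial U\cap B_3$. Then for $t\in\br$ and $0<h<\frac12$,
\[
\int_{U\cap B_1\cap\{t<x_d<t+h\}}|\nabla u|^2\le C_d\,h\,|\log h|^2\int_{U\cap B_3}|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is real and that the last integral equals one. Define $\tilde u$ as in the proof of Lemma \ref{local}, where now $\chi\in C_0^\infty(B_3)$ equals one on $B_2$, and $\cB$ and the mean of $\phi$ refer to $B_3^+\setminus \overline{B_1}$. Then $\tilde u\in\cV(U)$, $\tilde u=u$ in $B_1$, and $\|\nabla\tilde u\|_{L^2}+\|\tilde f\|_{L^2}\le C_d$ by \eqref{force}.

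The translate $\tilde u_h=\tilde u(\cdot-he_d)$ belongs to $\cV(U)$ and has the same Dirichlet integral as $\tilde u$. Hence
\[
\int|\nabla(\tilde u-\tilde u_h)|^2=2\int\nabla\tilde u\cdot\nabla(\tilde u-\tilde u_h)=2\int\tilde f\cdot(\tilde u-\tilde u_h)\le C_dh .
\]
So the $L^2$ norms of $\nabla\tilde u$ on two adjacent slabs of thickness $h$ differ by at most $C_dh^{1/2}$. For $a(h)=h^{-1/2}\|\nabla\tilde u\|_{L^2(t<x_d<t+h)}$ this gives $a(h)\le a(2h)+C_d$. Iterate until $h\approx1$.
\end{proof}

Finally, fix a real $f$ and let $u_\Omega\in\cV(\Omega)$ be the solution of \eqref{stat}. If $\Omega'\subset\Omega$, then $u_{\Omega'}$ is the orthogonal projection of $u_\Omega$ onto $\cV(\Omega')$. Therefore
\begin{equation}\label{pyth}
\|\nabla u_\Omega\|_{L^2}^2-\|\nabla u_{\Omega'}\|_{L^2}^2=\|\nabla(u_\Omega-u_{\Omega'})\|^2_{L^2}=\min_{\varphi\in\cV(\Omega')}\|\nabla(u_\Omega-\varphi)\|_{L^2}^2 .
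\end{equation}
If both domains are Lipschitz, $\Omega\cap B_{4R}=B_{4R}^+$ and $\Omega\setminus\Omega'\subset B_{3R}$, we may take $\varphi=u_\Omega-u_\Omega^\flat$ and obtain
\begin{equation}\label{stab}
\|\nabla(u_\Omega-u_{\Omega'})\|_{L^2}\le C_d\|\nabla u_\Omega\|_{L^2(B^+_{4R})}.
\end{equation}

\section{Resolvent estimates at large scales}

In this section $r_0=1$ and $0<t\le R\le c$. Consider the cubes $Q$ of a grid of side $R$ that meet $\Omega$. Choose $x_Q\in Q\cap\Omega$ and set $D_Q=D(x_Q,2\sqrt d\,R)$. Define
\[
\|g\|_{p,R}=\big\|\big(\|g\|_{L^2(Q\cap\Omega)}\big)_Q\big\|_{\ell^p},\qquad
[\phi]_{p,R}=\frac1R\,\Big\|\Big(\big\|\phi-\fint_{D_Q}\phi\big\|_{L^2(D_Q)}\Big)_Q\Big\|_{\ell^p}.
\]
Each $D_Q$ meets a bounded number of cubes, and each cube meets a bounded number of the sets $D_Q$. Our aim is the following estimate.

\begin{thm}\label{large}
Let $2<p\le\infty$. There are $N\ge1$ and $C$, depending only on $d$, $p$, $\theta$ and the Lipschitz character, with the following property. If $\lambda\in\Sigma_\theta$, $R=N|\lambda|^{-1/2}\le c$ and $f\in L^2_\sigma(\Omega)$, then the solution of \eqref{Stokes} satisfies
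\[
|\lambda|\,\|u\|_{p,R}+|\lambda|^{1/2}\|\nabla u\|_{p,R}\le C\|f\|_{p,R}.
\]
\end{thm}

We first treat a Neumann problem with data in the boundary layer $\Omega^t=\{x\in\Omega:\dist(x,\partial\Omega)\le2t\}$.

\begin{lemma}\label{neumann}
Let $h\in L^2(\Omega;\mathbb C^d)$ vanish outside $\Omega^t$. Suppose $\pi\in H^1(\Omega)$ satisfies $\int\nabla\pi\cdot\nabla\psi=\int h\cdot\nabla\psi$ for all $\psi\in H^1(\Omega)$. Then for $2\le p\le\infty$,
\[
[\pi]_{p,R}\le C(t/R)^{\frac12-\frac1p}\|h\|_{p,R}.
\]
\end{lemma}

\begin{proof}
For $p=2$ use Poincar\'e's inequality and $\|\nabla\pi\|_{L^2}\le\|h\|_{L^2}$. The map $h\mapsto(\pi-\fint_{D_Q}\pi)_Q$ is linear, so by interpolation only $p=\infty$ remains.

Fix $Q$ and $g\in L^2(D_Q)$ with mean zero and norm one. Let $\psi$ solve $-\Delta\psi=g$ in $\Omega$ with zero Neumann data. Then $\|\nabla\psi\|_{L^2}\le CR$ and $\int\pi g=\int h\cdot\nabla\psi$. It suffices to prove
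\begin{equation}\label{sum}
\sum_{Q'}\|\nabla\psi\|_{L^2(Q'\cap\Omega^t)}\le C(tR)^{1/2}.
\end{equation}
We need two estimates. The first is that, for some $\alpha>0$ and all $s\ge R$,
\begin{equation}\label{decay}
\|\nabla\psi\|_{L^2(\Omega\setminus B(x_Q,s))}\le CR\,(R/s)^{\frac d2-1+\alpha}.
\end{equation}
We may assume that $s/R$ is large. Let $k$ be a field of unit $L^2$ norm vanishing in $B(x_Q,s)$, and let $\xi$ solve the problem in the lemma with $k$ in place of $h$. By the De Giorgi--Nash estimate for the Neumann problem, the oscillation of $\xi$ on $D_Q$ is at most $C(R/s)^\alpha s^{1-d/2}$. Since $\int k\cdot\nabla\psi=\int g\xi$ and $g$ has mean zero, \eqref{decay} follows.

The second estimate is
\begin{equation}\label{layer}
\int_{\Omega^t\cap B(x,s)}|\nabla\psi|^2\le \frac{Ct}{s}\int_{D(x,2s)}\big(|\nabla\psi|^2+s^2|g|^2\big),\qquad x\in\overline\Omega,\ \ s\le c .
\end{equation}
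To see it, rescale to $s=1$, subtract from $\psi$ its mean on $D(x,2)$, and multiply by a cut-off function supported in $B(x,2)$. The product solves a Neumann problem in $D(x,2)$ with interior and boundary data in $L^2$. It is therefore the sum of a Newtonian potential in $H^2$ and a harmonic function with Neumann data in $L^2$. The first term is handled by the trace inequality. The gradient of the second has its nontangential maximal function in $L^2$ by \cite{JK}. This gives \eqref{layer}.

Now split $\Omega$ into a ball of radius $CR$ about $x_Q$ and annuli $A_m$, $m\ge1$, of radii comparable to $2^mR$. Call the ball $A_0$. Covering $A_m$ by boundedly many balls of radius $c2^mR$, we get from \eqref{decay} and \eqref{layer} that
\[
\int_{A_m\cap\Omega^t}|\nabla\psi|^2\le C\,tR\,2^{-m(d-1+2\alpha)}.
\]
At most $C2^{m(d-1)}$ cubes meet $A_m\cap\Omega^t$. By Cauchy's inequality, $A_m$ contributes at most $C(tR)^{1/2}2^{-m\alpha}$ to the sum in \eqref{sum}.
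\end{proof}

\begin{lemma}\label{pressure}
Let $(u,\phi)$ solve \eqref{Stokes} with $f\in L^2_\sigma(\Omega)$. Put $t=|\lambda|^{-1/2}$ and $G=|f|+|\lambda||u|+|\lambda|^{1/2}|\nabla u|$. Then for $2\le p\le\infty$,
\[
[\phi]_{p,R}\le C(t/R)^{\frac12-\frac1p}\|G\|_{p,R}.
\]
\end{lemma}

\begin{proof}
The pressure is harmonic, and $\nabla\phi=\Delta u+f-\lambda u$. By (B),
\begin{equation}\label{necas}
\Big\|\phi-\fint_D\phi\Big\|_{L^2(D)}\le Ct\|G\|_{L^2(D)}\qquad\text{for }D=D(x,s),\ t\le s\le Ct.
\end{equation}
Choose $\chi\in C_0^\infty(\Omega)$ with $\chi=1$ outside $\Omega^t$, $\chi=0$ within distance $t$ of $\partial\Omega$, and $|\nabla\chi|\le C/t$. Let $\{\chi_k\}$ be a partition of unity on $\overline\Omega$, subordinate to balls $B(x_k,t)$ of bounded overlap, with $|\nabla\chi_k|\le C/t$. Set
\[
\pi=\chi\phi+(1-\chi)\sum_k\chi_k\fint_{D(x_k,t)}\phi .
\]
From \eqref{necas} and interior estimates for harmonic functions we obtain a bound on each ball of radius $t$. Summing these bounds gives
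\begin{equation}\label{pi}
t^{-1}\|\phi-\pi\|_{p,R}+\|\nabla\pi\|_{p,R}+\|\chi\nabla\phi\|_{p,R}\le C\|G\|_{p,R}.
\end{equation}
Define a field $w$ by $w_i=\sum_j\partial_j\big(\chi(\partial_ju_i-\partial_iu_j)\big)$. It is divergence free and compactly supported in $\Omega$, and
\[
|w-\chi(\nabla\phi-f+\lambda u)|=|w-\chi\Delta u|\le CG .
\]
In particular $w\in L^2_\sigma(\Omega)$. The field $h=\nabla\pi-f+\lambda u-w$ vanishes outside $\Omega^t$, and $\|h\|_{p,R}\le C\|G\|_{p,R}$ by \eqref{pi}. Since $\nabla\pi-h\in L^2_\sigma(\Omega)$, Lemma \ref{neumann} applies to $\pi$. Finally, $[\phi-\pi]_{p,R}\le C(t/R)\|G\|_{p,R}$ by \eqref{pi}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{large}]
Let $\chi\in C_0^\infty(B(x_Q,2\sqrt d\,R))$ equal one on $Q$, with $|\nabla\chi|\le C/R$. Test \eqref{Stokes} with $\chi^2\bar u$, after subtracting from $\phi$ its mean $c_Q$ on $D_Q$. Since $\lambda\in\Sigma_\theta$,
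\[
\int_\Omega\chi^2\big(|\nabla u|^2+|\lambda||u|^2\big)\le C\|\chi u\|_{L^2}\,\big\|\,|f|+R^{-1}|\nabla u|+R^{-1}|\phi-c_Q|\,\big\|_{L^2(D_Q)}.
\]
Hence $\|G\|_{L^2(Q\cap\Omega)}$ is at most a constant times the last factor. Take $\ell^p$ norms and use Lemma \ref{pressure} with $R=Nt$:
\[
\|G\|_{p,R}\le C\|f\|_{p,R}+C\big(N^{-1}+N^{\frac1p-\frac12}\big)\|G\|_{p,R}.
\]
There are finitely many cubes, so $\|G\|_{p,R}<\infty$. The last term is absorbed when $N$ is large.
\end{proof}

\section{Flow past a hollow tree}

In this section we work with real vector fields in $\br^n$, $n=d-1\ge3$. We write $\Pi=\{x_1=0\}$, and $B^\pm(a,s)$ for the halves of $B(a,s)$ on which $\pm x_1>0$.

Fix $0<\varep<1/(13n)$; this number is unrelated to the one in Theorem \ref{main-1}. Let $\rho$ be a small parameter and put
\[
\delta=\rho^\varep .
\]
Here and in Section 5, $\|\cdot\|$ is the $L^2$ norm over the whole space. The constants $c$ and $C$ may depend on $d$ and $\varep$ but not on $\rho$, and $\rho$ is always taken sufficiently small.

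\begin{thm}\label{tree}
For arbitrarily small $\rho$ there exist real numbers $r$ and $P$, a compact set $Z\subset B_C\cap\{x_1\le0\}$, a disc $I_*=\Pi\cap B(a_*,r)\subset B_C\setminus Z$ with $a_*\in\Pi$, fields $V$ and $\Phi$, and a function $q\in L^2(\br^n)$, such that the following hold with
\[
\eta=|P|\,r^{n/2},\qquad\Lambda=(\delta\eta)^{-2}.
\]
\begin{enumerate}
\item[(i)] $\rho\le r\le\rho^{2/n}$ and $\delta^{6n+3}\le\eta\le1$.
\item[(ii)] $V\in C^\infty_{0,\sigma}(B_{2\Lambda})$, $\|\nabla V\|\le C$, and $V=-e_1$ on $B(a_*,3r)$ and in a neighborhood of $Z$.
\item[(iii)] For every $\varphi\in C_0^\infty(\br^n\setminus Z;\br^n)$,
\begin{gather}
\Big|\int\nabla V\cdot\nabla\varphi-\int q\dv\varphi+P\int_{I_*}\varphi_1\Big|\le C\delta\eta\,\|\nabla\varphi\|,\label{resid}\\
\int|q||\varphi|\le C\Lambda\|\nabla\varphi\|.\label{leak}
\end{gather}
\item[(iv)] $\Phi\in C^\infty_{0,\sigma}(B_C\setminus Z)$, $\int_{I_*}\Phi_1=1$ and $\|\nabla\Phi\|\le Cr^{-n/2}$.
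\end{enumerate}
\end{thm}

Thus $e_1+V$ is nearly a Stokes flow past $Z$, except for a pressure jump $P$ across the hole $I_*$. Part (iv) says that the circuit through this hole has the least possible resistance. Estimate \eqref{leak} will limit the leakage in the additional variable $x_d$.

We begin with the tree. Let $\nu=n-2-\varep$, define $\beta\in(0,\frac12)$ by $\beta^{-\nu}=2^{n-2}$, and take $\rho=\beta^m$. The vertices of generation $k$, $0\le k\le m$, are the points
\[
\Big(0,\ \sum_{j<k}\beta^j\omega_j,\ \beta^k\Big)\in\br\times\br^{n-2}\times\br,\qquad\omega_j\in\{-1,1\}^{n-2}.
\]
Edges of generation $k$ are the segments joining a vertex of generation $k$ to its $2^{n-2}$ children. The root is $a_*=(0,0,1)$. The vertices of generation $m$ are called tips, and there are $\rho^{-\nu}=\delta\rho^{2-n}$ of them. Since $\beta<\frac12$, the vertices of generation $k$ are $c\beta^k$-separated. Consequently, a ball of radius $t\ge\beta^k$ contains at most $C(t/\beta^k)^\nu$ of them.

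For a tip $a$, let $\Gamma_a(s)$, $\rho\le s\le1$, be the path from $a$ to the root, parametrized by the last coordinate. For a small $b>0$ define the flat plate
\[
K=\Pi\cap\bigcup_{a}\ \bigcup_{\rho\le s\le1}\overline{B(\Gamma_a(s),bs)} .
\]
Let $1-h$ be the equilibrium potential of $K$. Then $h$ is continuous, harmonic off $K$, zero on $K$, and tends to $1$ at infinity. Boundary values on $K$ are always taken from the side $x_1>0$.

\begin{lemma}\label{tips}
One can fix $b>0$, depending only on $n$ and $\varep$, so that the balls $B(a,b\rho)$ about the tips are disjoint and $\delta/(2\rho)\le\partial_1h(a)\le C/\rho$ at every tip $a$.
\end{lemma}

\begin{proof}
The upper bound follows from $0\le h\le1$ by odd reflection in $B(a,b\rho)$.

Segments have zero capacity because $n\ge3$. So the part of $K$ around an edge of generation $k$ has capacity at most $\kappa(b)\beta^{k(n-2)}$, where $\kappa(b)\to0$ as $b\to0$. By subadditivity, and since $\nu<n-2$,
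\[
\operatorname{cap}\big(K\cap\overline{B(a,t)}\big)\le C\kappa(b)\sum_{\beta^k\le Ct}(t/\beta^k)^\nu\beta^{k(n-2)}\le C\kappa(b)\,t^{n-2}
\]
for $\rho\le t\le1$, with $C$ independent of $b$. Likewise $\operatorname{cap}K\le C\kappa(b)$, so $h(a+e_1)\ge\frac12$ for small $b$.

Let $\omega$ be the harmonic measure in $B=B(a,t)$ of $\partial B\cap\{x_1>t/2\}$, and let $U$ be the equilibrium potential of $K\cap\overline B$. Harnack's inequality in $\{x_1>0\}$ and the maximum principle give
\[
h\ge c_n\,h(a+te_1)\,(\omega-U)\quad\text{in }B .
\]
At the point $a+\vartheta te_1$, with $0<\vartheta\le\frac12$, we have $\omega\ge c_n$ and $U\le C\kappa(b)\vartheta^{2-n}$. Hence there is $c_0=c_0(n)>0$ such that $h(a+\vartheta te_1)\ge c_0h(a+te_1)$, provided $b$ is small in terms of $\vartheta$ and $\varep$.

Choose first $\vartheta$ with $\vartheta^\varep\le c_0$, and then $b$. If $t$ is the first power of $\vartheta$ with $t\le\rho$, iteration gives $h(a+te_1)\ge\frac12t^\varep$. By the Poisson representation in the half-space, $h(a+te_1)/t$ is nonincreasing in $t$. So $\partial_1h(a)\ge\frac12t^{\varep-1}\ge\frac12\rho^{\varep-1}$.
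\end{proof}

For a compact set $E$, let $X(E)$ be the completion of $C_0^\infty(\br^n\setminus E;\br^n)$ in the norm $\|\nabla\varphi\|$. Fix a smooth divergence-free field $v_\infty$ that vanishes on a ball containing the unit neighborhood of $K$ and equals $e_1$ outside a larger ball.

The flow normal to a flat plate is given by the classical formulas
\[
v_0=he_1-x_1\nabla h,\qquad q_0=-2\partial_1h .
\]
Indeed, $\dv v_0=0$ and $\Delta v_0=\nabla q_0$ off $K$. Since $\|x_1\nabla^2h\|\le C\|\nabla h\|\le C$, the field $x_1\nabla h$ has finite Dirichlet integral and zero trace on $\Pi$. Therefore $v_0\in v_\infty+X(K)$ and $\|\nabla v_0\|+\|q_0\|\le C$. Note also that $\nabla v_0=0$ on the relative interior of $K$.

We now give the plate a small thickness. Write $x=(x_1,\xi)$, identify $\xi$ with a point of $\Pi$, and set
\[
\zeta(\xi)=\delta^5\dist(\xi,\Pi\setminus K),\qquad T=\{(x_1,\xi):\xi\in K,\ -\zeta(\xi)\le x_1\le0\}.
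\]
Let $v$ minimize $\|\nabla v\|$ among the divergence-free fields in $v_\infty+X(T)$. Put $\alpha=\delta^{12}\rho$ and $I_a=\Pi\cap B(a,\alpha)$.

\begin{lemma}\label{thick}
The field $v-v_\infty$ lies in the closure of $C^\infty_{0,\sigma}(\br^n\setminus T)$, and $v$ has a pressure $q$ with $\|\nabla v\|+\|q\|_{L^2(\br^n\setminus T)}\le C$. There are a set $S$ of at least $c\delta^3\rho^{2-n}$ tips and a number $P$ with $\delta/\rho\le|P|\le C/\rho$ such that
\begin{equation}\label{holes}
|\nabla v|+|q-P|\le C\delta|P|\qquad\text{on }I_a,\ a\in S.
\end{equation}
\end{lemma}

\begin{proof}
Up to a null set, $\br^n\setminus T$ is the union of the graph domains $O_+=\{x_1>0\}$ and $O_-=\{x_1<-\zeta(\xi)\}$. Suppose $\nabla g\in L^2$ and $\int\nabla g\cdot\nabla\varphi=0$ for all $\varphi\in C^\infty_{0,\sigma}(\br^n\setminus T)$. Then $\Delta g=\nabla\pi$ off $T$. By (B), applied in $O_+$, in $O_-$ and outside a large ball, $\pi$ can be normalized so that $\|\pi\|_{L^2(\br^n\setminus T)}\le C\|\nabla g\|$. With $g=v$ this gives the pressure $q$. If $g\in X(T)$ is divergence free, it gives $\|\nabla g\|^2=\int\pi\dv g=0$, which proves the density assertion.

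Next we compare $v$ with $v_0$. Define $\tilde v$ to be $v_0$ in $O_+$, zero in $T$, and $v_0(x_1+\zeta(\xi),\xi)$ in $O_-$. Approximating $v_0$ by smooth fields that vanish near $K$ shows that $\tilde v\in v_\infty+X(T)$. Since $|\nabla\zeta|\le\delta^5$, we have $\|\nabla\tilde v\|\le\|\nabla v_0\|+C\delta^5$ and $\|\dv\tilde v\|\le C\delta^5$. Removing the divergence by (B) in $O_-$, we find $\|\nabla v\|\le\|\nabla v_0\|+C\delta^5$.

The field $v-v_0\in X(K)$ is divergence free, so $\int\nabla v_0\cdot\nabla(v-v_0)=0$. Using this and (B) in $O_+$, we get
\[
\|\nabla(v-v_0)\|^2+\|q-q_0\|^2_{L^2(O_+)}\le C\delta^5 .
\]
Regularity at a flat boundary, in the disjoint half-balls $B^+(a,b\rho)$, now yields
\[
\sum_a\ \sup_{I_a}\big(|\nabla(v-v_0)|+|q-q_0|\big)^2\le C\delta^5\rho^{-n}.
\]
There are $\delta\rho^{2-n}$ tips. For at least half of them, therefore, the supremum of $|\nabla(v-v_0)|+|q-q_0|$ is at most $C\delta^2/\rho$.

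On $I_a$ we have $\nabla v_0=0$ and $|q_0-q_0(a)|\le C\alpha/\rho^2\le C\delta^2/\rho$. By Lemma \ref{tips}, the numbers $-q_0(a)$ lie in $[\delta/\rho,C/\rho]$. Divide this interval into $C\delta^{-2}$ intervals of length $\delta^2/\rho$. One of them contains $-q_0(a)$ for at least $c\delta^3\rho^{2-n}$ of the selected tips. Let $S$ consist of these tips, and let $P$ be one of the corresponding values $q_0(a)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tree}]
\emph{Step 1. The obstacle.} Define $r$ by
\[
r^n=|S|\,\alpha^n .
\]
Then $c\delta^{12n+3}\rho^2\le r^n\le\delta^{12n+1}\rho^2$, which gives (i). Also $\delta|P|\ge1$, so $r^{n/2}\le\delta\eta$. Put
\[
w(s)=\delta^6\rho\,(s/\rho)^{\frac{n-1}{n+1}},\qquad W=\bigcup_{a\in S}\ \bigcup_{\rho\le s\le1}B^-(\Gamma_a(s),w(s)).
\]
We have $w(s)\le\delta^6s$, $\alpha\le w(\rho)$ and $r\le w(1)$. Hence $B^-(\Gamma_a(s),4w(s))\subset T$. We remove from $T$ the channel $W$ and the holes:
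\[
Z=T\setminus\Big(W\cup I_*\cup\bigcup_{a\in S}I_a\Big).
\]
This set is compact, and the balls $B(a_*,r)$ and $B(a,\alpha)$, $a\in S$, do not meet it. Extend $q$ by $P$ in $W$ and by zero in the rest of $T$.

\smallskip
\emph{Step 2. The stress on the holes.} Let $\varphi\in C_0^\infty(\br^n\setminus Z;\br^n)$. Integration by parts in $\br^n\setminus T$ and in $W$ gives
\[
\int\nabla v\cdot\nabla\varphi-\int q\dv\varphi=\int_{I_*\cup\,\bigcup_{a\in S} I_a}\big\{(q-P)\varphi_1-\partial_1v\cdot\varphi\big\}.
\]
Since $\varphi$ vanishes on $\Pi\cap B(a,2\alpha)\setminus I_a$, we have
\[
\int_{I_a}|\varphi|\le C\alpha^{n/2}\|\nabla\varphi\|_{L^2(B(a,2\alpha))} .
\]
By \eqref{holes} and Cauchy's inequality, the holes $I_a$ contribute at most $C\delta|P|r^{n/2}\|\nabla\varphi\|=C\delta\eta\|\nabla\varphi\|$. Regularity at a flat boundary gives $|\nabla v|+|q|\le C$ on $B^+(a_*,b/2)$. The Sobolev trace inequality gives
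\begin{equation}\label{trace}
\int_{I_*}|\varphi|\le Cr^{n/2}\|\nabla\varphi\| .
\end{equation}
Since $r^{n/2}\le\delta\eta$, this proves \eqref{resid} with $v$ in place of $V$.

\smallskip
\emph{Step 3. The channel.} Let $W_k$ be the part of $W$ formed with $\beta^{k+1}\le s\le\beta^k$, and put $w_k=w(\beta^k)$. If $(x_1,\xi)\in W_k$, then $(-2w_k,\xi)\in Z$. Hence $\|\varphi\|_{L^2(W_k)}\le Cw_k\|\nabla\varphi\|$. Moreover $|W_k|\le C\beta^{k(1-\nu)}w_k^{n-1}$ and $w_k^{n+1}\le\rho^2\beta^{k(n-1)}$. It follows that
\begin{equation}\label{leak-W}
|P|\int_W|\varphi|\le C|P|\rho\sum_k\beta^{k(n-\nu)/2}\,\|\nabla\varphi\|\le C\|\nabla\varphi\| .
\end{equation}

\emph{Step 4. The field $V$.} The pair $(v-e_1,\,q1_{\br^n\setminus T})$ solves the Stokes system in $\br^n$ with a force supported in $T$ and bounded in $H^{-1}$. The fundamental solution therefore gives $|v-e_1|\le C|x|^{2-n}$ and $|\nabla v|+|q|\le C|x|^{1-n}$ for large $|x|$. So on $\{|x|>\Lambda\}$ the $L^2$ norms of $\nabla v$ and $q$, and the $L^{2n/(n-2)}$ norm of $v-e_1$, are at most $C\Lambda^{-1/2}=C\delta\eta$.

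By Lemma \ref{thick} there is $v'\in v_\infty+C^\infty_{0,\sigma}(\br^n\setminus T)$ with $\|\nabla(v'-v)\|\le\delta\eta$. Use \eqref{flat} in $B^+(a_*,4r)$ to make $v'$ vanish on $B(a_*,3r)$. This changes its gradient by at most $C(r^{n/2}+\delta\eta)$ in $L^2$. Then cut off $v'-e_1$ in the annulus $\Lambda<|x|<2\Lambda$, and correct the divergence there by (B). Call the result $V$. It satisfies (ii), and $\|\nabla(V-v)\|\le C\delta\eta$.

Replace $q$ by $q1_{B_\Lambda}$. Then \eqref{resid} follows from Step 2. Estimate \eqref{leak} follows from \eqref{leak-W} and $\|\varphi\|_{L^2(B_\Lambda)}\le C\Lambda\|\nabla\varphi\|$.

\smallskip
\emph{Step 5. The field $\Phi$.} We use a variant of Bogovski\u{\i}'s formula along curves, as in \cite{ADM}. Fix $\Theta\in C_0^\infty(B_1)$ with integral one, and put $\Theta_{y,s}(x)=s^{-n}\Theta((x-y)/s)$. To a piecewise smooth path of balls $B(y(t),s(t))$ we attach the field
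\[
J(x)=\int\Theta_{y,s}(x)\Big(\dot y+\frac{\dot s}{s}(x-y)\Big)\,dt .
\]
The divergence of the integrand is $-\partial_t\Theta_{y,s}$. So $\dv J$ is the initial bump minus the final bump. The field $J$ is smooth, and
\begin{equation}\label{J}
|\nabla J|\le C\int s^{-n-1}(|\dot y|+|\dot s|)\,1_{B(y,s)}\,dt .
\end{equation}
For $a\in S$, follow the three paths below in succession.
\begin{enumerate}
\item Centers $a+te_1$ and radii $\max\{|t|/2,\alpha/4\}$, as $t$ decreases from $\alpha/2$ to $-w(\rho)/2$.
\item Centers $\Gamma_a(t)-\frac12w(t)e_1$ and radii $w(t)/4$, as $t$ increases from $\rho$ to $1$.
\item Centers $a_*+te_1$ and radii $\max\{|t|/2,r/4\}$, as $t$ increases from $-w(1)/2$ to $r/2$.
\end{enumerate}
The closures of all these balls avoid $Z$. Let $J$ be the average over $a\in S$ of the resulting fields. Its flux through $I_*$ is one.

We estimate the contributions to $\|\nabla J\|^2$ by \eqref{J}. The first paths have disjoint supports and contribute at most $C|S|^{-1}\alpha^{-n}=Cr^{-n}$. The third path contributes at most $Cr^{-n}$. On the second paths, an edge $e$ of generation $k$ carries a field with Dirichlet integral at most $C\beta^kw_k^{-n-1}$, multiplied by the proportion $\mu_e$ of $S$ that descends from $e$. These fields have supports of bounded overlap. In generation $k$ we have $\sum\mu_e^2\le\max\mu_e\le C|S|^{-1}(\beta^k/\rho)^\nu$. So the second paths contribute at most
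\[
\frac{C}{|S|}\sum_{k<m}\Big(\frac{\beta^k}{\rho}\Big)^\nu\frac{\beta^k}{w_k^{n+1}}
=\frac{C}{|S|\,\delta^{6(n+1)}\rho^n}\sum_{k<m}\Big(\frac{\beta^k}{\rho}\Big)^{-\varep}\le\frac{C}{|S|\alpha^n}=Cr^{-n}.
\]
Finally, $\dv J$ has mean zero, has compact support in a fixed half-ball $B^+(0,C)$, and satisfies $\|\dv J\|^2\le Cr^{-n}$. Set $\Phi=J-\cB(\dv J)$, with $\cB$ taken in that half-ball. Then (iv) holds.
\end{proof}

\section{Concentration of the shear}

We return to $\br^d$ and write $x=(x',z)\in\br^n\times\br$. Half-balls $B^+$ are again upper halves with respect to $z$, and $B'$ denotes a ball in $\br^n$. Fix a real force $f\in C_0^\infty(\br^d;\br^d)$, and let $u_\Omega$ be as in \eqref{pyth}.

We call $B(x_0,R)$ an \emph{$M$-flat ball} for $\Omega$ if $\Omega\cap B(x_0,R)=B^+(x_0,R)$, $f=0$ in $B(x_0,R)$, and
\[
0<\Big(\fint_{B^+(x_0,R)}|\nabla u_\Omega|^2\Big)^{1/2}\le M|\nabla u_\Omega(x_0)| .
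\]
The field $u_\Omega$ is smooth up to the flat boundary, vanishes there, and is divergence free. Hence $\nabla u_\Omega(x_0)=\tau\otimes e_d$ for a horizontal vector $\tau$, the shear. Boundary regularity gives
\begin{equation}\label{taylor}
|\nabla u_\Omega(x)-\tau\otimes e_d|\le C_d\,M|\tau|\,|x-x_0|/R\qquad\text{in }B^+(x_0,R/2).
\end{equation}
For a Lipschitz function $\psi\ge0$ on $\br^n$, let $\Omega[\psi]$ be the domain obtained by removing $x_0+\{0<z\le\psi(x')\}$ from $\Omega$. The main result of this section is the following.

\begin{thm}\label{step}
Let $0<\varep_0<\frac12$. There are $M\ge2$, $L>0$ and $\vartheta\in(0,\frac12)$, depending only on $d$ and $\varep_0$, with the following property. If $B(x_0,R)$ is $M$-flat for a bounded Lipschitz domain $\Omega$, then there are an $L$-Lipschitz function $\psi\ge0$ and an $M$-flat ball $B(\bar x,\vartheta R)$ for $\Omega[\psi]$ such that
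\begin{equation}\label{gain}
|\nabla u_{\Omega[\psi]}(\bar x)|\ge\vartheta^{-\frac n2+\varep_0}\,|\nabla u_\Omega(x_0)| .
\end{equation}
The new ball and the set $x_0+\{0<z\le\psi(x')\}$ lie in $B(x_0,\varep_0R/M)$.
\end{thm}

Take the objects of Theorem \ref{tree}; the numbers $\varep$ and $\rho$ will be fixed at the end. Let $\gamma=\gamma(d)$ be the exponent of Lemma \ref{edge} for a sufficiently large Lipschitz constant depending only on $d$. Put
\[
H=\Lambda^3=(\delta\eta)^{-6},\qquad\kappa=H^{-(d+1)/\gamma},\qquad M=\kappa^{-d}.
\]
We translate, dilate, rotate about the vertical axis, and multiply $f$ by a constant, so that $x_0=0$, $R=MH^d$ and $\tau=e_1$. Write $u=u_\Omega$. By \eqref{taylor},
\begin{equation}\label{shear}
|\nabla(u-ze_1)|\le CH^{1-d}\qquad\text{in }B^+_{6H}.
\end{equation}
Choose $0<\iota\le r^2$ so small that $V=-e_1$ and $\Phi=0$ on the $\iota$-neighborhood of $Z$. Set
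\[
\psi_0(x')=H\big(1-\iota^{-1}\dist(x',Z)\big)_+,\qquad\Omega_0=\Omega[\psi_0],\qquad u_0=u_{\Omega_0}.
\]
We first show that the jet appears in a vertical column.

\begin{lemma}\label{column}
There are $y\in B'(a_*,2r)$ and $r_1=cr$, with $c$ independent of $\Omega$ and $f$, such that $\psi_0=0$ on $B'(y,9r_1)$ and
\[
\int_{B'(y,r_1)\times(0,H)}|u_0|^2\ge c\,\eta^2r^2H^3 .
\]
\end{lemma}

\begin{proof}
Let $\ell=\Lambda^2$. Let $m(z)$ equal $z$ on $[0,H]$ and decrease linearly to zero on $[H,H+\ell]$. Let $m_1(z)$ equal $z$ on $[0,H-\ell]$ and decrease linearly to zero on $[H-\ell,H]$. Both functions vanish elsewhere. Since $\Lambda^{-1/2}=\delta\eta$,
\begin{equation}\label{m}
\|m_1\|\approx H^{3/2},\qquad\|m-m_1\|+\Lambda\|m'\|+\Lambda\|m_1'\|\le C\delta\eta H^{3/2}.
\end{equation}
Regard $V$ and $\Phi$ as horizontal fields in $\br^d$. Apply \eqref{flat} to $g=u-ze_1$ in $B^+_{4H}$; by \eqref{shear}, $\|\nabla g^\flat\|\le C$. The field
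\[
u^a=u-g^\flat+m(z)V(x')
\]
is divergence free, and it equals $z(e_1+V)$ for $|x'|<H$ and $0<z<H$. Hence $u^a\in\cV(\Omega_0)$, and $u^a=0$ on $B'(a_*,3r)\times(0,H)$.

Put $w=u_0-u^a$, and let $\varphi=(\varphi',\varphi_d)\in C^\infty_{0,\sigma}(\Omega_0)$. Both $u$ and $u_0$ satisfy the equation when tested with $\varphi$. Therefore
\[
\int\nabla w\cdot\nabla\varphi=\int\nabla g^\flat\cdot\nabla\varphi-\int m'\,V\cdot\partial_z\varphi'-\int m\,\nabla'V\cdot\nabla'\varphi' ,
\]
where $\nabla'$ acts in $x'$. We have $\|V\|_{L^2(\br^n)}\le C\Lambda$. By \eqref{m}, up to an error of at most $C\delta\eta H^{3/2}\|\nabla\varphi\|$ we may drop the first two terms and replace $m$ by $m_1$ in the third.

For $0<z<H$ the slice $\varphi(\cdot,z)$ vanishes near $Z$, so \eqref{resid} and \eqref{leak} apply to it. Because $\dv'\varphi'=-\partial_z\varphi_d$, the pressure term is
\[
\Big|\int m_1q\,\dv'\varphi'\Big|=\Big|\int m_1'\,q\,\varphi_d\Big|\le C\Lambda\|m_1'\|\,\|\nabla\varphi\| .
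\]
We conclude that, for all $\varphi\in\cV(\Omega_0)$,
\begin{equation}\label{L}
\Big|\int\nabla w\cdot\nabla\varphi-\mathcal L(\varphi)\Big|\le C\delta\eta H^{3/2}\|\nabla\varphi\|,\qquad
\mathcal L(\varphi)=P\int_0^Hm_1(z)\int_{I_*}\varphi_1 .
\end{equation}
By \eqref{trace}, the norm of $\mathcal L$ on $\cV(\Omega_0)$ is at most $C\eta H^{3/2}$. Testing with $m_1(z)\Phi(x')$ shows that it is at least $c\eta H^{3/2}$. Since $\delta$ is small, \eqref{L} gives
\[
\|\nabla w\|\approx\eta H^{3/2},\qquad\mathcal L(w)\ge\tfrac12\|\nabla w\|^2\ge c\eta^2H^3 .
\]
Recalling that $\eta=|P|r^{n/2}$, we obtain from Cauchy's inequality
\[
\int_0^H\!\!\int_{I_*}|w|^2\ge c\,\eta^2rH^3 .
\]
On the other hand,
\[
\int_0^H\!\!\int_{I_*}|w(\cdot+se_1)-w|^2\le s\|\nabla w\|^2\le Cs\,\eta^2H^3 .
\]
So if $r_1=cr$ with $c$ small, the lower bound persists on $I_*+se_1$ for $10r_1\le s\le20r_1$. Integrate in $s$, and cover the union of these discs by a bounded number of balls $B'(y,r_1)$ centered in it. One of these balls gives the stated bound, because $w=u_0$ there. Finally, $Z\subset\{x_1\le0\}$ and $\iota<r_1$, so $\psi_0=0$ on $B'(y,9r_1)$.
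\end{proof}

To obtain a new flat ball we raise a pillar inside this column.

\begin{proof}[\bf Proof of Theorem \ref{step}]
For $0\le t\le H$ put
\[
\psi_t=\psi_0+\min\big\{t,\,H(2-|x'-y|/r_1)_+\big\},\qquad\Omega_t=\Omega[\psi_t],\qquad u_t=u_{\Omega_t}.
\]
These functions are Lipschitz with constant $L=\max\{H/\iota,H/r_1\}$, and $\Omega\setminus\Omega_t\subset B_{2H}$. The top of the pillar is a horizontal disc $F_t$ at height $t$, of radius between $r_1$ and $2r_1$.

The pillar is a surface of revolution with a monotone profile. Near any of its points with $|x'-y|\ge r_1/2$ it is thus a Lipschitz graph at scale $r_1$, in the direction bisecting $e_d$ and the outward radial direction. The constant of this graph depends only on $d$. We may therefore use (B) and Lemma \ref{edge} near $F_t$ with uniform constants, and with $\gamma$ depending only on $d$.

\smallskip
\emph{Step 1. An upper bound.} By \eqref{shear} and \eqref{stab}, $\int_{B_{6H}}|\nabla u_t|^2\le CH^d$. Lemma \ref{slab}, rescaled by $2H$, gives
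\begin{equation}\label{upper}
\int_{\{|x'-y|<9r_1,\ |z-t|<9r_1\}}|\nabla u_t|^2\le C\frac rH\Big(\log\frac Hr\Big)^2H^d\le rH^d .
\end{equation}
In the last step we used $H\ge\rho^{-6\varep}$ and $r\ge\rho$.

\smallskip
\emph{Step 2. The choice of $t$.} Let $E(t)=\|\nabla u_t\|^2$. The field $u_H$ vanishes on the column of Lemma \ref{column}. By \eqref{pyth} and Sobolev's inequality on horizontal slices,
\[
E(0)-E(H)=\|\nabla(u_0-u_H)\|^2\ge cr^{-2}\int_{B'(y,r_1)\times(0,H)}|u_0|^2\ge c\eta^2H^3 .
\]
Choose $0<h\le\kappa^{d+1}r$ so that $H/h$ is an integer. Then for some $t\in[0,H-h]$,
\[
E(t)-E(t+h)\ge c\eta^2H^2h .
\]
Let $\mathcal N$ be the $4h$-neighborhood of $F_t$. Take a cut-off function $\chi$ that vanishes within distance $2h$ of $F_t$, equals one beyond distance $3h$, and satisfies $|\nabla\chi|\le C/h$. The set $\Omega_t\setminus\Omega_{t+h}$ lies within distance $h$ of $F_t$. Hence $\chi u_t-\cB(u_t\cdot\nabla\chi)\in\cV(\Omega_{t+h})$, where $\cB$ is taken in $\Omega_{t+h}\cap\{|x'-y|<3r_1,\ |z-t|<r_1\}$.

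Since $u_t$ vanishes below $F_t$, Poincar\'e's inequality gives $\|u_t\nabla\chi\|\le C\|\nabla u_t\|_{L^2(\mathcal N)}$. By \eqref{pyth} we obtain $E(t)-E(t+h)\le C\int_{\mathcal N}|\nabla u_t|^2$. As $\eta H\ge\delta^{-1}$,
\begin{equation}\label{lower}
\frac1h\int_{\mathcal N}|\nabla u_t|^2\ge2 .
\end{equation}

\emph{Step 3. The new ball.} Cover the rim of $F_t$ by a bounded number of balls of radius $cr_1$, and apply Lemma \ref{edge} together with \eqref{upper}. The points of $\mathcal N$ within distance $\kappa r_1$ of the rim contribute at most $C\kappa^\gamma H^d=C/H\le1$ to \eqref{lower}. The other points of $\mathcal N\cap\Omega_t$ lie directly above $F_t$, and they form a set of measure at most $Chr^n$. So one of them, say $x$, satisfies $|\nabla u_t(x)|\ge cr^{-n/2}$.

Let $\bar x\in F_t$ be the point below $x$, and put $R'=\kappa r_1/4$. Then $\Omega_t\cap B(\bar x,R')=B^+(\bar x,R')$. By \eqref{upper},
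\begin{equation}\label{avg}
\Big(\fint_{B^+(\bar x,R')}|\nabla u_t|^2\Big)^{1/2}\le C(H/\kappa)^{d/2}r^{-n/2}.
\end{equation}
Since $|x-\bar x|\le4h\le C\kappa^dR'$, boundary regularity gives
\[
|\nabla u_t(x)-\nabla u_t(\bar x)|\le C(\kappa H)^{d/2}r^{-n/2}.
\]
Now $\kappa H\to0$ as $\rho\to0$, so $|\nabla u_t(\bar x)|\ge cr^{-n/2}$. Moreover $C(H/\kappa)^{d/2}\le M$, so \eqref{avg} shows that $B(\bar x,R')$ is $M$-flat for $\Omega_t$.

\smallskip
\emph{Step 4. The parameters.} Put $\vartheta=R'/R=\kappa r_1/(4MH^d)$. Both $\kappa^{-1}$ and $M$ are powers of $H$ with exponents depending only on $d$. By Theorem \ref{tree}(i), $H\le\rho^{-6(6n+4)\varep}$ and $\rho\ge r^{n/2}$. Hence
\[
r^{1+k\varep}\le\vartheta\le r
\]
for some $k$ depending only on $d$. Fix $\varep$ so small that $(1+k\varep)(\frac n2-\varep_0)<\frac n2$. Then $cr^{-n/2}\ge\vartheta^{-n/2+\varep_0}$ for small $\rho$, which is \eqref{gain} with $\psi=\psi_t$. The removed set and the new ball lie in $B_{2H}$, and $2H\le\varep_0H^d=\varep_0R/M$ for small $\rho$. None of these choices depends on $\Omega$ or $f$.
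\end{proof}

\section{Proof of the main theorems}

We now put the pieces together, starting with the positive result.

\begin{proof}[\bf Proof of Theorem \ref{main-1}]
Rescale so that $r_0=1$. Let $2<p\le p_0$ and $f\in L^2_\sigma\cap L^p$, and take $R=N|\lambda|^{-1/2}$ as in Theorem \ref{large}. If $R>c$, then $|\lambda|\le C$. In this case \eqref{W} and the energy estimate give $\|u\|_{L^p}\le C\|f-\lambda u\|_{L^2}\le C\|f\|_{L^p}$.

If $R\le c$, apply Lemma \ref{local} with force $f-\lambda u$. With $G$ as in Lemma \ref{pressure},
\[
|\lambda|\,\|u\|_{L^p(Q\cap\Omega)}\le CN^2R^{\frac dp-\frac d2}\|G\|_{L^2(D_Q)} .
\]
Taking $\ell^p$ norms, and using Theorem \ref{large} and H\"older's inequality, we get
\[
|\lambda|\,\|u\|_{L^p(\Omega)}\le CR^{\frac dp-\frac d2}\|f\|_{p,R}\le C\|f\|_{L^p(\Omega)} .
\]
This proves (a) for $p>2$; the case $p=2$ is the energy estimate. Replacing $f$ by $\mathbb Pf$ does not change $u$, so (H) gives (b) for $p\ge2$. Duality gives (b) for $p<2$, and this contains the rest of (a).
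\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-3}]
Choose $\varep_0>0$, small in terms of $d$, such that $\frac dp+\varep_0<\frac{d-3}2$. Let $M$, $L$ and $\vartheta$ be given by Theorem \ref{step}.

Start with a smooth bounded domain $\Omega^0$, with connected boundary, that coincides with $\{z>0\}$ near the origin. It carries a smooth field $u^*\in\cV(\Omega^0)$ equal to $ze_1$ near $0$. This field solves \eqref{stat} with force $\mathbb P(-\Delta u^*)\in L^{2d}_\sigma(\Omega^0)$. By the $W^{2,p}$ estimates in smooth domains, the map $f\mapsto\nabla u_{\Omega^0}(0)$ is continuous on $L^{2d}_\sigma(\Omega^0)$. By density there is a real $f\in C^\infty_{0,\sigma}(\Omega^0)$ with $\nabla u_{\Omega^0}(0)\neq0$. Since $M\ge2$, the ball $B(0,R_0)$ is $M$-flat for $\Omega^0$ if $R_0$ is small.

Repeated use of Theorem \ref{step} gives decreasing domains $\Omega^k$ and nested $M$-flat balls $B(x^k,R_k)$, where $R_k=\vartheta^kR_0$. The shears $\tau_k$ satisfy
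\[
|\tau_k|\ge c\,\vartheta^{k(-\frac n2+\varep_0)} .
\]
Each step changes the boundary only where it was horizontal. The graphs describing $\partial\Omega^k$ near $0$ are therefore all $L$-Lipschitz, and they converge uniformly. Their limit defines a bounded Lipschitz domain $\Omega$ that contains the support of $f$. The set $\Omega^k\setminus\Omega$ lies in the closure of $B(x^k,\varep_0R_k/M)$.

Let $u=u_\Omega$ and fix $k$. Normalize so that $x^k=0$, $R_k=M$ and $\tau_k=e_1$. By \eqref{taylor} and \eqref{stab},
\[
\|\nabla(u-u_{\Omega^k})\|_{L^2}\le C_d\,\varep_0^{d/2}.
\]
With $s=\varep_0^{1/2}$, Poincar\'e's inequality and \eqref{taylor} give $\|u-ze_1\|_{L^2(B_s^+)}\le C_ds^{2+d/2}$. Since $\|ze_1\|_{L^2(B^+_s)}=c_ds^{1+d/2}$ and $\varep_0$ is small, $\|u\|_{L^2(B_s^+)}$ is bounded below independently of $k$. In the original variables, H\"older's inequality now yields
\[
\|u\|_{L^p(\Omega)}\ge c\,|\tau_k|\,R_k^{1+\frac dp}\ge c\,\vartheta^{k(\frac dp-\frac{d-3}2+\varep_0)},
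\]
with $c$ independent of $k$. The right-hand side tends to infinity.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor-D}]
Take $\Omega$, $f$ and $u$ from Theorem \ref{main-3} with $p=qd/(d-1)>p_+$; we may assume $q<\infty$. Let $u'$ be the smooth solution in $\br^d$ with force $f$, and put $v=u'-u$. By (R), $v$ is the solution of the $L^2$ Dirichlet problem with data $u'|_{\partial\Omega}$. It does not belong to $L^p(\Omega)$.

The inequality $\|g\|_{L^{2d/(d-1)}(\Omega)}\le C\|(g)^*\|_{L^2(\partial\Omega)}$ holds for continuous functions $g$ \cite[Section 5]{Shen-2012}. With $g=|v|^{q/2}$ it shows that $(v)^*\notin L^q(\partial\Omega)$. The last assertion follows from Theorem \ref{main-3}, because $W^{1,s}\subset L^p$ for some $p>p_+$ when $s>\frac{2d}{d-1}$.
\end{proof}

For $p>1$ the next lemma is due to Shen \cite[Appendix C]{Shen-2026}. We include a direct proof to keep the paper self-contained.

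\begin{lemma}\label{low}
Let $1\le p<\frac32$. There is a bounded Lipschitz domain in $\br^d$ in which \eqref{res} fails for $f\in C^\infty_{0,\sigma}$ as $\lambda\to+\infty$.
\end{lemma}

\begin{proof}
Consider the Lipschitz cone
\[
\mathcal K=\big\{x\in\br^3:\ x_3>L(x_1^2-x_2^2)(x_1^2+x_2^2)^{-1/2}\big\}.
\]
Its section $\mathcal K\cap\mathbb S^2$ consists of two lobes joined within distance $1/L$ of the north pole. Test the Rayleigh quotient with $\operatorname{sgn}x_2$, cut off logarithmically near that pole. This shows that the first positive Neumann eigenvalue $\alpha(\alpha+1)$ of the section tends to zero as $L\to\infty$. Fix $L$ so that $0<\alpha<\frac16$ and $3/p>2+13\alpha$. Let $\Theta$ be a corresponding eigenfunction, extended to be homogeneous of degree zero, and put $\psi=|x|^\alpha\Theta$.

Let $\Omega=(\mathcal K\cap B_1)\times(0,1)^{d-3}$. For a radial cut-off function $\chi\in C_0^\infty(B_1)$ equal to one near $0$, we have $\Delta(\chi\psi)=k(|x|)\Theta$ with $k\in C_0^\infty(0,1)$. Define
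\[
g=\frac{|x|^2k(|x|)}{\alpha(\alpha+1)}\nabla\Theta,\qquad v=g+\nabla(\chi\psi),
\]
and regard these as fields on $\Omega$. Then $g$ is bounded, $v=\mathbb Pg$, and $v=\nabla\psi$ near the edge of $\Omega$.

The field $v$ lies in $W^{1,3/2}(\mathcal K\cap B_1)\subset H^{1/2}(\mathcal K\cap B_1)$. Its extension by zero therefore lies in $H^{1/2-\alpha}(\br^d)$. The domain $\Omega$ is star-shaped with respect to a ball. Averaging the dilations of $v$ by the factor $1-t$ about points of this ball, with a smooth weight, gives $v_t\in\cV(\Omega)$ with $\|v-v_t\|_{L^2}+t\|\nabla v_t\|_{L^2}\le Ct^{1/2-\alpha}$. The field $w=(1+t^2A)^{-1}v$ minimizes $\|v-w\|_{L^2}^2+t^2\|\nabla w\|_{L^2}^2$, so it satisfies the same bound. If \eqref{res} holds for $\lambda=t^{-2}$, then by symmetry
\begin{equation}\label{pair}
\Big|\int f\cdot w\Big|=\Big|\int g\cdot(1+t^2A)^{-1}f\Big|\le C\|f\|_{L^p},\qquad f\in C^\infty_{0,\sigma}(\Omega).
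\end{equation}

There is $\Psi\in C_0^\infty(\br^3\setminus\{0\};\br^3)$ with $\int_{\mathcal K}\operatorname{curl}\Psi\cdot\nabla\psi\ne0$. Otherwise $1_{\mathcal K}\nabla\psi$ would be free of both curl and divergence in $\br^3\setminus\{0\}$, hence analytic, hence zero. For small $R$ put $t=R^{1+6\alpha}$ and $h=R^{1+12\alpha}$. Let $\chi_h$ be a cut-off function in $\mathcal K$ that rises from $0$ to $1$ between the distances $h$ and $2h$ from $\partial\mathcal K$. Let $f$ be $\operatorname{curl}(\chi_h\Psi(\cdot/R))$, multiplied by a fixed bump of integral one in the remaining variables. Then $\|f\|_{L^p}\le Ch^{-1}R^{3/p}$.

In $\int f\cdot w$, the term containing $\nabla\chi_h$ is at most $CRh^{1/2}\|\nabla w\|_{L^2}$, by Poincar\'e's inequality. In the other term we replace $w$ by $v$, and then $\chi_h$ by $1$. This gives
\[
\Big|\int f\cdot w\Big|\ge cR^{1+\alpha}-CRh^{\frac12}t^{-\frac12-\alpha}-CR^{\frac12}t^{\frac12-\alpha}-Ch^{\frac12}R^{\frac12+\alpha}\ge\tfrac c2R^{1+\alpha}
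\]
for small $R$. Now \eqref{pair} says that $R^{1+\alpha}\le CR^{3/p-1-12\alpha}$, which is false as $R\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
Suppose first that $p>p_+$. Choose $q\in(p_+,p)$, and take $\Omega$ and $f$ from Theorem \ref{main-3}, so that $A^{-1}f\notin L^q$. We claim that there is no $\lambda\in\Sigma_\theta$ for which $T=\lambda(\lambda+A)^{-1}$ is bounded on $L^2_\sigma\cap L^p$ in the $L^p$ norm.

Assume that it is, with norm $C_0$. On $L^2_\sigma$ the operator $T$ is compact and normal, and $1$ is not an eigenvalue. Given $0<\mu<1$, choose a polynomial $\pi$ with $\pi(1)=1$ that vanishes at the eigenvalues of modulus greater than $\mu$. Then
\[
\|T^k\pi(T)f\|_{L^2}\le C\mu^k,\qquad\|T^k\pi(T)f\|_{L^p}\le CC_0^k .
\]
If $\mu$ is small, H\"older's inequality shows that $\sum_kT^k\pi(T)f$ converges in $L^q$. The function $\pi_1(s)=(1-\pi(s))/(1-s)$ is a polynomial, and
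\[
\lambda A^{-1}f=T(1-T)^{-1}f=T\pi_1(T)f+\sum_{k\ge1}T^k\pi(T)f .
\]
Thus $A^{-1}f\in L^q$. This contradiction proves the claim.

If $p<\frac32$, use Lemma \ref{low}. If $\frac32\le p<p_-$, then $p'>p_+$. By (H), an estimate for solenoidal forces in $L^p$ would extend to all forces, and by duality it would then hold in $L^{p'}$. This is false in the domain just used for the exponent $p'$.

Finally consider general forces. The failure for $p<p_-$ has already been shown, and the failure for $p>p_-'$ follows from it by duality.
\end{proof}

\end{document}
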